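\documentclass[11pt, reqno, letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Carleson's theorem in non-homogeneous setting]{Carleson's theorem for Walsh series in non-homogeneous setting}
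\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The products of the normalized martingale differences of a measure $\nu$ on $[0,1)$ form its Walsh system, an orthonormal basis in $L^2(\nu)$ which in general is not uniformly bounded. We prove that the expansion of every $f\in L^2(\nu)$ in this basis converges almost everywhere with respect to the absolutely continuous part of $\nu$. No doubling or $A_\infty$ condition is assumed.

More generally, for normalized martingale differences $r_k$ on an arbitrary filtration, every $\ell^2$ series in the products of the $r_k$ converges almost everywhere on the set where $\sum_k\E_{k-1}(|r_k|-1)^2<\infty$. This condition is sharp. In particular, Carleson's theorem fails for some dyadic doubling measures.

The proof replaces the selection of trees by an explicit Bellman function.
\end{abstract}

\maketitle

\section{Introduction}

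Two classical orthonormal bases are built from the dyadic martingale differences: the Haar system and the Walsh system. Both make sense when the Lebesgue measure is replaced by another reference measure $\nu$.

For the Haar system this replacement costs little. The expansions converge almost everywhere by the martingale convergence theorem. Thiele, Treil and Volberg \cite{TTV} proved that even the sharp $A_2$ bound for the martingale multipliers holds for every $\nu$; see also \cite{La}.

For the Walsh system the almost everywhere convergence in $L^2$ is a much deeper fact. It was proved for the Lebesgue measure by Billard \cite{Bi}, following Carleson's theorem \cite{Ca}, and was extended to $L^p$ by Sj\"olin \cite{Sj}. In this paper we find out how much of it survives in the non-homogeneous situation.

We show that Carleson's theorem holds for \emph{every} absolutely continuous measure of full support, and more generally on the absolutely continuous part of any measure of full support. On the other hand, unlike the result of \cite{TTV}, it does not hold for all measures, and not even for all dyadic doubling ones. The dividing line is the square summability of the biases with which the intervals split their mass between their halves. This is the condition familiar from Kakutani's theorem \cite{Ka}.

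The natural generality here is that of \emph{product systems} of martingale differences $r_k$, which belong to the $W$-systems of Alexits \cite{Al}. Waterman \cite{Wa} pointed out that such systems are of two different kinds, according to whether or not $|r_k|\le1$. For unimodular $r_k$ the Carleson theorem is due to Schipp \cite{Sch}; see also the survey \cite{Sch2}. Our theorem extends Schipp's to non-unimodular $r_k$, under the best possible condition on the size of $|r_k|-1$.

Let us explain why the known proofs do not apply. In the arguments of \cite{Ca, Fe, LT}, and in their outer measure form \cite{DT}, all wave packets living on an interval have essentially the same modulus. For a general measure the modulus depends on the frequency, and the Walsh functions can be unbounded at almost every point even when $\nu$ is equivalent to the Lebesgue measure. Each partial sum is still a conjugated martingale multiplier, but \emph{its reference measure changes with the index of the partial sum}. So the maximal operator is a supremum of multipliers acting in different non-homogeneous spaces. The counterexample in Section \ref{s:counter} shows that this difficulty is real.

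Our main tool is the function
\begin{equation}\label{Bell}
\cB(a,b,m)=\Bigl((|a|^2+m)^2+\tfrac1{16}|b|^2\Bigr)^{3/4}.
\end{equation}
Here $a$ is a wave packet coefficient, $m$ is the mass of the tile, and $b$ is the dual coefficient. The sum of $\cB$ over the tiles of one scale grows, on average, by at least a fixed multiple of the contribution of that scale to the Carleson operator. A deviation of $|r_k|$ from $1$ produces errors of the first order, and the point is that the convexity of $\cB$ absorbs them, leaving only errors of the second order.

The variables $a$, $b$, $m$ come from the usual time-frequency analysis \cite{Fe, LT}, and energy arguments have been used in this subject before. Bellman functions depending on the frequency appear in \cite{MTT} and \cite{Ko}; the latter paper also refers to earlier unpublished work. The recent $L^3$ estimates for the triangular Hilbert transform and its dyadic model \cite{OA} contain the $L^3$ bound for the Carleson operator, by \cite{KTZ}. They rest on a cubic energy of matrices (cf.\ \cite{LLWW}), and \eqref{Bell} has the same homogeneity. Two-point inequalities for $\ell^q$ sums of wave packet coefficients, like Lemma \ref{l:two-point} below, were used for the classical Walsh system in \cite{CJOW}. All these works deal with the Lebesgue measure. We use none of their results, and the proofs below need only standard martingale theory.

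One natural case is not settled here: we do not know whether Carleson's theorem holds for the Bernoulli measure with a constant non-zero bias.

\section{Setup}\label{s:setup}

Let $(\cX,\fS,\nu)$ be a probability space with a filtration $\fS_0\subset\fS_1\subset\dots$. Nothing is assumed about the filtration; in particular, it need not be atomic. We write $\E$ for the integral with respect to $\nu$ and $\E_k$ for the conditional expectation with respect to $\fS_k$.

\begin{df}
A \emph{Rademacher sequence} is a sequence of complex functions $r_k\in L^2(\nu)$, $k\ge1$, such that $r_k$ is $\fS_k$-measurable and
\begin{equation}\label{Rad}
\E_{k-1}r_k=0,\qquad \E_{k-1}|r_k|^2=1 .
\end{equation}
Its \emph{Walsh system} consists of the products
\[
W_n:=\prod_{k\ge1}r_k^{n_k},\qquad n=\sum_{k\ge1}n_k2^{k-1},\quad n_k\in\{0,1\},
\]
and its \emph{defects} are the functions
\[
\delta_k:=\E_{k-1}(|r_k|-1)^2=2-2\,\E_{k-1}|r_k| .
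\]
\end{df}

Integrating out the factors one by one, starting with the last, we see from \eqref{Rad} that the system $(W_n)_{n\ge0}$ is orthonormal. For $c=(c_n)_{n\ge0}\in\ell^2$ we put
\[
S_n:=\sum_{j<n}c_jW_j .
\]
If $c_j=\E(f\overline{W_j})$ we write $S_nf$.

\subsection{The Walsh system of a measure}\label{s:measure}
Our main example is the following. Let $\nu$ be a Borel probability measure on $[0,1)$ of \emph{full support}, meaning that $\nu(I)>0$ for all dyadic intervals $I$. Let $\fS_k$ be generated by the collection $\cD_k$ of dyadic intervals of length $2^{-k}$. On an interval $I\in\cD_{k-1}$ with the halves $I_+$, $I_-$ define
\[
\e_k:=\1_{I_+}-\1_{I_-},\qquad
\beta_k:=\frac{\nu(I_+)-\nu(I_-)}{\nu(I)},\qquad
r_k:=\frac{\e_k-\beta_k}{(1-\beta_k^2)^{1/2}} .
\]
We call $\beta_k$ the \emph{biases} of $\nu$. The restriction of $r_k$ to $I$ is a multiple of the Haar function of $I$ in $L^2(\nu)$, and \eqref{Rad} holds. One computes
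\begin{equation}\label{beta-delta}
\E_{k-1}|r_k|=(1-\beta_k^2)^{1/2},\qquad\text{so}\qquad \beta_k^2\le\delta_k\le2\beta_k^2 .
\end{equation}
Counting dimensions, we see that $W_n$, $n<2^k$, span the $\fS_k$-measurable functions. Thus $(W_n)$ is an orthonormal basis in $L^2(\nu)$, and $S_{2^k}f=\E_kf$. For the Lebesgue measure it is the Walsh--Paley system.

\begin{rem*}
Let $\Delta_k^{(n)}$ be the martingale differences with respect to the measure $W_n^2\,d\nu$. Formula \eqref{Sn} below can be rewritten as
\[
S_nf=W_n\sum_kn_k\Delta^{(n)}_k(f/W_n),
\]
which is the representation by martingale multipliers mentioned in the Introduction. The weights $W_n^2$ need not be uniformly bounded. For example, if $\beta_k\equiv1/(k+1)$, then $\nu$ is equivalent to the Lebesgue measure by \cite{Ka}, but $\sup_n|W_n|=\prod_k\max(1,|r_k|)=\infty$ almost everywhere.
\end{rem*}

\section{Main results}

\begin{thm}\label{t:ae}
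For any Rademacher sequence and any $c\in\ell^2$ the series $\sum_nc_nW_n$ converges almost everywhere on the set $\{\sum_k\delta_k<\infty\}$.
\end{thm}

\begin{cor}\label{c:ac}
Let $\nu$ be a probability measure of full support on $[0,1)$, and let $w\,dx$ be its absolutely continuous part. Then for every $f\in L^2(\nu)$ we have $S_nf\to f$ almost everywhere with respect to $w\,dx$.
\end{cor}

These statements follow from a maximal inequality.

\begin{thm}\label{t:max}
Let a Rademacher sequence satisfy $|r_k|\le R$ for all $k$ and $\sum_k\delta_k\le K$ almost everywhere. Then
\[
\Bigl\|\sup_n|S_n|\Bigr\|_{L^2(\nu)}\le Ce^{CK}\|c\|_{\ell^2},
\]
where $C$ depends only on $R$.
\end{thm}

The square summability cannot be weakened at all.

\begin{thm}\label{t:sharp}
Let $0\le\theta_k\le1/2$. The following statements are equivalent:
\begin{enumerate}
\item[(i)] $\sum_k\theta_k^2<\infty$.
\item[(ii)] For every measure $\nu$ on $[0,1)$ with $|\beta_k|\le\theta_k$, the operator $f\mapsto\sup_n|S_nf|$ is bounded in $L^2(\nu)$.
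\item[(iii)] For every such $\nu$ and every $f\in L^2(\nu)$, $S_nf\to f$ $\nu$-almost everywhere.
\end{enumerate}
Moreover, if \textup{(i)} fails, then there are a measure $\nu$ with $|\beta_k|\le\theta_k$ and $f\in L^2(\nu)$ such that $\sup_n|S_nf|=\infty$ $\nu$-almost everywhere.
\end{thm}

All measures in Theorem \ref{t:sharp} are dyadic doubling, since $\nu(I_\pm)\ge\nu(I)/4$.

\begin{rem*}
Theorem \ref{t:ae} is sharp among conditions on the size of the defects, but its hypothesis is not necessary for an individual system. For instance, if the $r_k$ are independent and symmetric, then they are distributed as $\e_kr_k$ with independent fair signs $\e_k$. Conditioning on the $r_k$, we get the convergence from Billard's theorem.
\end{rem*}

\section{Proof of the maximal inequality}\label{s:max}

In this section and the next one $C$ denotes constants depending only on $R$. Note that $R\ge1$.

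\subsection{First reductions}
By the monotone convergence theorem it suffices to estimate $\max_{n<2^N}|S_n|$ for a fixed $N$. We can assume that $c\ne0$ and that $c_n=0$ for $n\ge2^N$. Put $f:=\sum_nc_nW_n$.

For $0\le k\le N$ let $\Omega_k$ be the set of binary words $\omega=(\omega_{k+1},\dots,\omega_N)$, so $\Omega_N$ consists of the empty word. These words play the role of frequency intervals. Put $W_\omega:=\prod_{j>k}r_j^{\omega_j}$. For $k\ge1$, $\omega\in\Omega_k$ and $i\in\{0,1\}$, we denote by $i\omega\in\Omega_{k-1}$ the word obtained by placing $i$ in position $k$. For $n<2^N$ let $n_{>k}:=(n_{k+1},\dots,n_N)$.

Define the $\fS_k$-measurable functions
\[
a_k(\omega):=\sum_{n:\ n_{>k}=\omega}c_n\prod_{j\le k}r_j^{n_j},\qquad \omega\in\Omega_k .
\]
Then $a_N(\varnothing)=f$ and
\begin{equation}\label{rec-a}
a_k(\omega)=a_{k-1}(0\omega)+r_k\,a_{k-1}(1\omega).
\end{equation}
Sorting the indices $j<n$ by the highest digit in which they differ from $n$, we get
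\begin{equation}\label{Sn}
S_n=\sum_{k:\ n_k=1}a_{k-1}(0\,n_{>k})\,W_{n_{>k}} .
\end{equation}

Let $n(x)$ be an $\fS_N$-measurable index at which the maximum is attained, and let $g$ be a bounded $\fS_N$-measurable function. For each $k$ the sets
\[
A_\omega:=\{x:\ n(x)_{>k}=\omega\},\qquad\omega\in\Omega_k,
\]
form a partition of $\cX$. For $\omega\in\Omega_k$ put
\[
b_k(\omega):=\E_k\bigl(gW_\omega\1_{A_\omega}\bigr),\qquad
m_k(\omega):=\E_k\bigl(|gW_\omega|\1_{A_\omega}\bigr).
\]
For $k\ge1$ define $b_k^i(\omega)$ and $m_k^i(\omega)$, $i=0,1$, by the same formulas with $\1_{A_{i\omega}}$ in place of $\1_{A_\omega}$. Then
\[
|b_k^i|\le m_k^i,\qquad b_k=b_k^0+b_k^1,\qquad m_k=m_k^0+m_k^1,
\]
and
\begin{equation}\label{rec-b}
\begin{aligned}
b_{k-1}(0\omega)&=\E_{k-1}b_k^0(\omega),&\qquad b_{k-1}(1\omega)&=\E_{k-1}\bigl(r_kb_k^1(\omega)\bigr),\\
m_{k-1}(0\omega)&=\E_{k-1}m_k^0(\omega),& m_{k-1}(1\omega)&=\E_{k-1}\bigl(|r_k|m_k^1(\omega)\bigr).
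\end{aligned}
\end{equation}
By \eqref{Sn},
\[
\bigl|\E\bigl(g\,S_{n(\cdot)}\bigr)\bigr|\le\E\sum_{k=1}^NG_k,\qquad
G_k:=\sum_{\omega\in\Omega_k}|a_{k-1}(0\omega)|\,\bigl|\E_{k-1}b^1_k(\omega)\bigr| .
\]
So, by duality, Theorem \ref{t:max} follows from the estimate
\begin{equation}\label{goal}
\E\sum_{k=1}^NG_k\le Ce^{CK}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}

\subsection{Reduction to two one-step inequalities}
We consider the function $\cB$ from \eqref{Bell} on the domain $a,b\in\C$, $|b|\le m$. There it satisfies
\begin{equation}\label{B-size}
(|a|^2+m)^{3/2}\le\cB(a,b,m)\le\bigl(\tfrac{17}{16}\bigr)^{3/4}(|a|^2+m)^{3/2}\le2\bigl(|a|^3+m^{3/2}\bigr).
\end{equation}
We will deduce \eqref{goal} from the following two lemmas, whose proofs are postponed to Section \ref{s:Bellman}. In both of them $a_0,a_1\in\C$, and $r$ is a random variable with
\[
\E r=0,\qquad\E|r|^2=1,\qquad|r|\le R,\qquad\delta:=\E(|r|-1)^2 .
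\]

\begin{lm}\label{l:Bellman}
Let $b^i$, $m^i$, $i=0,1$, be bounded random variables with $|b^i|\le m^i$, and let
\[
\cB_0:=\cB(a_0,\,\E b^0,\,\E m^0),\qquad \cB_1:=\cB\bigl(a_1,\,\E(rb^1),\,\E(|r|m^1)\bigr).
\]
Then
\[
\E\,\cB(a_0+ra_1,\,b^0+b^1,\,m^0+m^1)\ge(1-C\delta)(\cB_0+\cB_1)+\tfrac1{60}|a_0|\,|\E b^1| .
\]
\end{lm}

\begin{lm}\label{l:two-point}
With $s=15/8$,
\[
\bigl(|a_0|^3+|a_1|^3\bigr)^{s/3}\le(1+C\delta)\,\E|a_0+ra_1|^s .
\]
\end{lm}

Each lemma involves only finitely many random variables, so we can apply it to their conditional distribution given $\fS_{k-1}$.

\begin{rem*}
If $|r_k|\equiv1$, then Lemma \ref{l:Bellman}, together with \eqref{rec-a} and \eqref{rec-b}, gives a telescoping sum:
\[
\frac1{60}\,\E\sum_kG_k\le\E\,\cB(f,g,|g|)\le2\,\E\bigl(|f|^3+|g|^{3/2}\bigr).
\]
This is already the classical $L^3$ estimate of the Walsh--Carleson operator.
\end{rem*}

\subsection{Estimates of the variables}
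Put
\[
\Psi_k:=\Bigl(\sum_{\omega\in\Omega_k}|a_k(\omega)|^3\Bigr)^{1/3},\qquad\Psi^*:=\max_{0\le k\le N}\Psi_k .
\]
By \eqref{rec-a},
\begin{equation}\label{jump}
\Psi_k\le(1+R)\Psi_{k-1}.
\end{equation}
Lemma \ref{l:two-point} and the triangle inequality in $\ell^{3/s}$ give
\[
\Psi_{k-1}^s\le(1+C\delta_k)\Bigl(\sum_{\omega\in\Omega_k}\bigl(\E_{k-1}|a_k(\omega)|^s\bigr)^{3/s}\Bigr)^{s/3}
\le(1+C\delta_k)\,\E_{k-1}\Psi_k^s .
\]
Since $\delta_k$ is $\fS_{k-1}$-measurable, $\Psi_k^s\prod_{j\le k}(1+C\delta_j)$ is a submartingale. The product lies between $1$ and $e^{CK}$, and $\Psi_N=|f|$. Therefore Doob's inequality in $L^{2/s}$ yields
\begin{equation}\label{Psi*}
\|\Psi^*\|_{L^2}\le Ce^{CK}\|f\|_{L^2}.
\end{equation}

Next we estimate the masses. Let $\rho=|r_j|-1$. Then $\E_{j-1}\rho=-\delta_j/2$ and $|\rho|\le R$, so
\[
\E_{j-1}|r_j|^3=\E_{j-1}(1+\rho)^3\le1+C\delta_j .
\]
Conditioning successively, we get $\E_k\bigl(|W_\omega|^3\prod_{k<j\le N}(1+C\delta_j)^{-1}\bigr)\le1$. Hence $\E_k|W_\omega|^3\le e^{CK}$ for $\omega\in\Omega_k$. The sets $A_\omega$, $\omega\in\Omega_k$, are disjoint, so H\"older's inequality gives
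\begin{equation}\label{mass}
\sum_{\omega\in\Omega_k}m_k(\omega)^{3/2}\le e^{CK}\sum_{\omega\in\Omega_k}\E_k\bigl(|g|^{3/2}\1_{A_\omega}\bigr)=e^{CK}\,\E_k|g|^{3/2}.
\end{equation}

\subsection{Stopping times and the end of the proof}
For $\ell\in\Z$ let $\tau_\ell$ be the first $k$ for which $\Psi_k>2^\ell$, with $\tau_\ell:=N$ if there is no such $k$. These stopping times increase with $\ell$. They equal $0$ for $\ell$ near $-\infty$ and $N$ for $\ell$ near $+\infty$. So the intervals $(\tau_{\ell-1},\tau_\ell]$ partition $\{1,\dots,N\}$.

Fix $\ell$ and $\eta>0$, and put
\[
\sigma:=\tau_{\ell-1},\quad\tau:=\tau_\ell,\quad F:=\{\sigma<\tau\},\quad\lambda:=2^\ell,\quad
\mu:=\eta+\bigl(\E_\sigma|g|^{3/2}\bigr)^{2/3}.
\]
The set $F$ and the function $\mu$ are $\fS_\sigma$-measurable, and $F\subset\{\Psi^*>2^{\ell-1}\}$. On the set $\{k\ge\sigma\}$ define
\[
\bB_k:=\lambda\mu\sum_{\omega\in\Omega_k}\cB\Bigl(\frac{a_k(\omega)}\lambda,\frac{b_k(\omega)}\mu,\frac{m_k(\omega)}\mu\Bigr).
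\]
The set $\{\sigma<k\le\tau\}$ belongs to $\fS_{k-1}$, and $\mu$ is $\fS_{k-1}$-measurable on it. So Lemma \ref{l:Bellman}, \eqref{rec-a} and \eqref{rec-b} show that on this set
\begin{equation}\label{step}
\tfrac1{60}G_k\le\E_{k-1}\bB_k-\bB_{k-1}+C\delta_k\bB_{k-1}.
\end{equation}

On $F\cap\{\sigma\le k\le\tau\}$ we have $\Psi_k\le(1+R)\lambda$, by the definition of $\tau$ and \eqref{jump}. So \eqref{B-size} and \eqref{mass} give there
\[
\bB_k\le Ce^{CK}\,\E_kH,\qquad H:=\lambda\bigl(\mu+\mu^{-1/2}|g|^{3/2}\bigr).
\]
Now sum \eqref{step} over $\sigma<k\le\tau$ and integrate. The first two terms telescope, and $\bB_\sigma\ge0$. In the last term $\delta_k\1_{\{\sigma<k\le\tau\}}$ is $\fS_{k-1}$-measurable, so $\E_{k-1}H$ can be replaced by $H$. We get
\[
\E\sum_{\sigma<k\le\tau}G_k\le Ce^{CK}\,\E\Bigl(\1_FH\Bigl(1+\sum_k\delta_k\Bigr)\Bigr)\le Ce^{CK}(1+K)\,\E(\1_FH).
\]
Conditioning on $\fS_\sigma$, we see that $\E(\1_FH)\le2\lambda\,\E(\1_F\mu)$.

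Let $g^*:=\max_k(\E_k|g|^{3/2})^{2/3}$. Letting $\eta\to0$, absorbing $1+K$ into the exponential and summing over $\ell$, we obtain
\[
\E\sum_{k=1}^NG_k\le Ce^{CK}\,\E\Bigl(g^*\sum_{\ell:\ 2^{\ell-1}<\Psi^*}2^\ell\Bigr)\le Ce^{CK}\,\E(g^*\Psi^*).
\]
By Doob's inequality in $L^{4/3}$ we have $\|g^*\|_{L^2}\le4\|g\|_{L^2}$. Together with \eqref{Psi*} this gives \eqref{goal}. Thus Theorem \ref{t:max} is reduced to Lemmas \ref{l:Bellman} and \ref{l:two-point}.

\section{Investigation of the Bellman function}\label{s:Bellman}

Throughout this section $\rho:=|r|-1$ and $u:=r/|r|$, with $u:=1$ where $r=0$. Thus
\begin{equation}\label{rho}
r=u(1+\rho),\qquad|\rho|\le R,\qquad\E\rho^2=\delta,\qquad\E\rho=-\delta/2 .
\end{equation}

\subsection{Proof of Lemma \ref{l:Bellman}}

\subsubsection{Preliminaries}
We identify $\R\times\C$ with the Euclidean space $\R^3$. The Hessian of the function $v\mapsto|v|^{3/2}$ is at least $\frac34|v|^{-1/2}$ times the identity. So Taylor's formula with the integral remainder gives, for $|v|\le2$, $v\ne0$, and all $h\in\R^3$,
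\begin{equation}\label{convex}
|v+h|^{3/2}\ge|v|^{3/2}+\tfrac32|v|^{-1/2}(v,h)+\tfrac15\Gamma(h),
\end{equation}
where $\Gamma(h):=\min\bigl(|h|^2,|h|^{3/2}\bigr)$. Indeed, the remainder is at least $\frac38|h|^2(2+|h|)^{-1/2}$.

Put
\[
b_0:=\E b^0,\quad b_1:=\E(rb^1),\quad X_0:=|a_0|^2+\E m^0,\quad X_1:=|a_1|^2+\E(|r|m^1).
\]
If $X_0=X_1=0$ there is nothing to prove. Multiplying $a_i$ by $\kappa>0$ and $b^i$, $m^i$ by $\kappa^2$ multiplies both sides of the inequality by $\kappa^3$. So we can assume that for some $j\in\{0,1\}$
\[
X_j=1,\qquad t:=X_{1-j}\le1 .
\]
In particular, $\cB_0+\cB_1\ge1$. Define
\[
X:=|a_0+ra_1|^2+m^0+m^1,\qquad
V:=\Bigl(X,\ \tfrac14u^j(b^0+b^1)\Bigr),\qquad
v:=\bigl(1,\ \tfrac14b_j\bigr),
\]
and put $h:=V-v$, $D:=\E\,\Gamma(h)$. The left side of the desired inequality is $\E|V|^{3/2}$. Moreover,
\begin{equation}\label{sizes}
\cB_j=|v|^{3/2},\qquad1\le|v|^2\le\tfrac{17}{16},\qquad\cB_{1-j}\le\bigl(\tfrac{17}{16}\bigr)^{3/4}t\le1.05\,t .
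\end{equation}

\subsubsection{Negligible terms}
We call a quantity \emph{negligible} if for every $\eta>0$ its modulus is at most $\eta(t+D)+C(\eta,R)\delta$. Clearly $\delta$ and $(t\delta)^{1/2}$ are negligible. We claim that so are
\begin{equation}\label{negl}
\E\bigl(|\rho|\,|h|\bigr)\qquad\text{and}\qquad\E\bigl(|\rho|\,m^{1-j}\bigr).
\end{equation}

If $|h|\le1$, then $|\rho||h|\le\eta|h|^2+\rho^2/\eta$. If $|h|>1$, then comparing $|\rho|$ with $\eta|h|^{1/2}$ we get $|\rho||h|\le\eta|h|^{3/2}+R\rho^2/\eta^2$. So the first quantity is negligible.

For the second one write $m=m^{1-j}$. Since $|\rho|\le\eta+\rho^2/\eta$ and $m\le X\le1+|h|$, we have
\[
\E(|\rho|m)\le\eta\,\E m+\eta^{-1}\bigl(\delta+R\,\E(|\rho||h|)\bigr).
\]
For both values of $j$,
\begin{equation}\label{Em}
\E m\le t+\E(|\rho|m).
\end{equation}
So for $\eta\le1/2$ we get $\E(|\rho|m)\le2\eta t+2\eta^{-1}\bigl(\delta+R\,\E(|\rho||h|)\bigr)$. It remains to apply the estimate of the first quantity with a smaller parameter.

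\subsubsection{The mean of $h$}
We show that
\begin{equation}\label{Eh}
\E h=\bigl(t,\ \tfrac14z\bigr)+e,\qquad\text{where }|z|\le t\text{ and }e\text{ is negligible.}
\end{equation}
Since $\E|a_0+ra_1|^2=|a_0|^2+|a_1|^2$, we have $\E X=1+t-\E(\rho m^1)$.

Let first $j=0$. Then $\E(b^0+b^1)-b_0=z-\E(\rho b^1)$, where $z:=\E(|r|b^1)$ satisfies $|z|\le t$. So $e=-\E\bigl(\rho\cdot(m^1,b^1/4)\bigr)$, which is negligible by \eqref{negl}.

Let now $j=1$. By \eqref{rho},
\[
\E\bigl(u(b^0+b^1)\bigr)-b_1=z-\E(\rho ub^1),\qquad z:=\E(ub^0),\quad|z|\le t .
\]
So $e=-\E\bigl(\rho\cdot(m^1,ub^1/4)\bigr)$. In this case $m^1$ is not small, and we have to use cancellation. By the definition of $h$,
\[
\bigl(m^1,\tfrac14ub^1\bigr)=v+h-\bigl(m^0,\tfrac14ub^0\bigr)-\bigl(|a_0+ra_1|^2,0\bigr).
\]
Multiply this by $\rho$ and take the expectation. The first term on the right gives $-v\delta/2$. The next two are negligible by \eqref{negl}. For the last one,
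\[
\E\bigl(\rho|a_0+ra_1|^2\bigr)=|a_0|^2\,\E\rho+2\re\bigl(\overline{a_0}a_1\E(\rho r)\bigr)+|a_1|^2\,\E\bigl(\rho(1+\rho)^2\bigr).
\]
Here $|a_0|^2\le t$, $|a_1|\le1$, $|\E(\rho r)|\le\delta^{1/2}$, and $|\E(\rho(1+\rho)^2)|\le C\delta$ by \eqref{rho}. So this term is at most $C\delta+2(t\delta)^{1/2}$ in modulus, and \eqref{Eh} is proved.

\subsubsection{The gain}
Since $|b_j|\le1$ and $|z|\le t$, the inner product of $v$ with $(t,z/4)$ is at least $\frac{15}{16}t$. Also $\frac32\cdot\frac{15}{16}\cdot(\frac{17}{16})^{-1/4}>1.38$. So \eqref{convex}, \eqref{sizes} and \eqref{Eh} give
\begin{equation}\label{gain}
\begin{aligned}
\E|V|^{3/2}-\cB_0-\cB_1&\ge(1.38-1.05)\,t+\tfrac15D-2|e|\\
&\ge\tfrac1{10}(t+D)-C\delta .
\end{aligned}
\end{equation}
It remains to show that
\begin{equation}\label{cost}
|a_0|\,|\E b^1|\le6(t+D)+C\delta .
\end{equation}

If $j=0$, then $|a_0|\le1$ and $|\E b^1|\le\E m^1$. So \eqref{cost} follows from \eqref{Em} and \eqref{negl}.

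Let $j=1$, and let $h'\in\C$ be the second component of $h$. Then $b^0+b^1=\overline u\,(b_1+4h')$. Since $\E r=0$, we have $|\E u|=|\E(\rho u)|\le\delta^{1/2}$. Therefore
\[
|\E b^1|\le|\E b^0|+|\E u|+4\,\E|h|\le t+\delta^{1/2}+4\,\E|h| .
\]
Now $|a_0|\le t^{1/2}\le1$ and $t^{1/2}|h|\le t+\Gamma(h)$, so \eqref{cost} holds in this case as well.

Combining \eqref{gain} with \eqref{cost} and recalling that $\cB_0+\cB_1\ge1$, we get the lemma. \qed

\subsection{Proof of Lemma \ref{l:two-point}}
We can assume that $|a_0|^2+|a_1|^2=1$. Put $\kappa:=|a_0a_1|^2$. Since $x^{3/2}\le(x+x^2)/2$ for $x\ge0$, we have $|a_0|^3+|a_1|^3\le1-\kappa$. So the left side of the desired inequality is at most $1-5\kappa/8$.

Let $Y:=|a_0+ra_1|^2$. Then $\E Y=1$, $Y\le1+R^2$, and
\[
Y-1=2\re(\overline{a_0}a_1r)+|a_1|^2(|r|^2-1),\qquad\text{so}\qquad\E(Y-1)^2\le8\kappa+C\delta .
\]
By the convexity of $y\mapsto y^{-1/16}$ we have $Y^{15/16}\ge Y-Y(Y-1)/16$. Hence
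\[
\E Y^{15/16}\ge1-\tfrac1{16}\E(Y-1)^2\ge1-\kappa/2-C\delta .
\]
Thus the left side is at most $\E Y^{15/16}+C\delta$. Since $\E Y^{15/16}\ge(1+R^2)^{-1/16}$, the lemma follows. \qed

\section{Almost everywhere convergence}\label{s:ae}

\subsection{Proof of Theorem \ref{t:ae}}
Under the assumptions of Theorem \ref{t:max} the series converges almost everywhere: it suffices to apply the maximal inequality to the tails of $c$. We reduce the general case to this one by changing the $r_k$ on small sets.

Take the product of $\cX$ with a probability space carrying independent variables $U_k$, uniform on $[0,1]$, and fair signs $\xi_k$. Adjoin $U_j,\xi_j$, $j\le k$, to $\fS_k$. This does not affect \eqref{Rad} or the defects. Put
\[
Q_k:=\{|r_k|>2\}\cup\{U_k<4\delta_k\},\qquad\pi_k:=\E_{k-1}\1_{Q_k}.
\]
On $\{|r_k|>2\}$ we have $|r_k|-1>1$ and $|r_k|\le2(|r_k|-1)$. Therefore
\begin{equation}\label{Qk}
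\min(4\delta_k,1)\le\pi_k\le5\delta_k,\qquad\E_{k-1}\bigl(|r_k|^2\1_{Q_k}\bigr)\le8\delta_k .
\end{equation}
Where $\pi_k>0$, define $y_k$ and $s_k\ge0$ by
\[
y_k=\pi_k^{-1}\E_{k-1}(r_k\1_{Q_k}),\qquad|y_k|^2+s_k^2=\pi_k^{-1}\E_{k-1}\bigl(|r_k|^2\1_{Q_k}\bigr),
\]
and put $y_k=s_k=0$ elsewhere.

Fix $k_0\ge0$. For $k>k_0$ let $P_k:=\{\sum_{k_0<j\le k}\delta_j\le1/5\}\in\fS_{k-1}$, and put
\[
\wt r_k:=\begin{cases}
r_k&\text{on }P_k\setminus Q_k,\\
y_k+s_k\xi_k&\text{on }P_k\cap Q_k,\\
\xi_k&\text{outside }P_k .
\end{cases}
\]
By the choice of $y_k$ and $s_k$, the functions $\wt r_k$ satisfy \eqref{Rad}. On $P_k$ we have $|y_k|^2+s_k^2\le2$ by \eqref{Qk}, so $|\wt r_k|\le2$. The defect of $\wt r_k$ is at most $\delta_k+\pi_k\le6\delta_k$ on $P_k$ and vanishes outside $P_k$. So the sum of the defects is at most $6/5$. Consequently every $\ell^2$ series in the Walsh system of $(\wt r_k)_{k>k_0}$ converges almost everywhere.

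Let $(W'_n)$ be the Walsh system of $(r_k)_{k>k_0}$. For $0\le i<2^{k_0}$ we have $W_{i+2^{k_0}n}=W_iW'_n$. So $\sum_nc_nW_n$ converges at each point at which all the series $\sum_nc_{i+2^{k_0}n}W_n'$, $0\le i<2^{k_0}$, converge. Hence it converges almost everywhere on the set
\begin{equation}\label{good}
\{\wt r_k=r_k\text{ for all }k>k_0\}.
\end{equation}
By \eqref{Qk} and the conditional Borel--Cantelli lemma, almost every point of $\{\sum_k\delta_k<\infty\}$ lies in only finitely many $Q_k$. Such a point belongs to the set \eqref{good} for all large $k_0$. This proves the theorem on the product space, and so, by Fubini's theorem, on $\cX$. \qed

\subsection{Proof of Corollary \ref{c:ac}}
Let $Z_k:=2^k\nu(I)$ on $I\in\cD_k$. This is a non-negative martingale with respect to the Lebesgue measure, it converges to $w$ almost everywhere, and $|Z_k-Z_{k-1}|=|\beta_k|Z_{k-1}$.

By Austin's theorem \cite{Au}, the squares of the increments of an $L^1$-bounded martingale are summable almost everywhere. So $\sum_k\beta_k^2<\infty$ almost everywhere on $\{w>0\}$. By \eqref{beta-delta} and Theorem \ref{t:ae}, $S_nf$ converges almost everywhere with respect to $w\,dx$. The limit is $f$, because $S_{2^k}f=\E_kf$. \qed

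\section{A counterexample}\label{s:counter}

In this section we prove Theorem \ref{t:sharp}. If $|\beta_k|\le1/2$, then $|r_k|\le\sqrt3$. So (i) implies (ii) by Theorem \ref{t:max} and \eqref{beta-delta}, and (ii) implies (iii) as in Section \ref{s:ae}. It remains to construct the divergent series when $\sum_k\theta_k^2=\infty$.

We define $\nu$ by prescribing each $\beta_k$ as a function of the digits $\e_1,\dots,\e_{k-1}$. The idea is to keep the digits fair on a small set which supports $f$. Outside this set we use the biases to make different Walsh functions live on almost disjoint sets.

\subsection{Amplification}
Let $J$ be a finite interval of integers with $\sum_{k\in J}\theta_k^2\ge L$, and let $T\ge1$ be a function of the digits preceding $J$. We say that we \emph{amplify to level $T$ on $J$} if for $k\in J$ we put
\[
\beta_k:=\theta_k\quad\text{if }\Bigl|\prod_{j\in J,\ j<k}r_j\Bigr|<T,\qquad\beta_k:=0\quad\text{otherwise.}
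\]

\begin{lm}\label{l:amp}
With this choice let $V:=\prod_{k\in J}r_k$. Then $|V|\le2T$ and, conditionally on the digits preceding $J$,
\[
\E V^2=1,\qquad\E\bigl(V^2\1_{\{|V|<T\}}\bigr)\le Te^{-L/2}.
\]
\end{lm}

\begin{proof}
Once the modulus of the partial product reaches $T$, it does not change any more. Since $|r_k|\le\sqrt3$, we get $|V|\le2T$. The identity follows from \eqref{Rad}.

On $\{|V|<T\}$ we have $\beta_k=\theta_k$ for all $k\in J$. So the last expectation is at most $T$ times the expectation of $|V|$ in the model where $\beta_k\equiv\theta_k$ on $J$. By \eqref{beta-delta} the latter equals $\prod_{k\in J}(1-\theta_k^2)^{1/2}\le e^{-L/2}$.
\end{proof}

\subsection{The building block}
Fix $N\ge2$, and put $\lambda:=(2N)^N$ and $L:=4\log\lambda$. Starting from any given index, choose consecutive finite intervals of integers $J_1,\dots,J_{N+1}$ such that $\sum_{k\in J_i}\theta_k^2\ge L$ for each $i$. Let $V_i:=\prod_{k\in J_i}r_k$.

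On $J_1$ put $\beta_k=0$. For $2\le i\le N$, put $\beta_k=0$ on $J_i$ if $V_1=\dots=V_{i-1}=1$, and amplify to level $N$ on $J_i$ otherwise. The sets
\[
D_i:=\{V_1=\dots=V_{i-1}=1,\ V_i=-1\},\qquad1\le i\le N,
\]
are disjoint, and $\nu(D_i)=2^{-i}$. Define
\[
Y:=2^{i-1}\prod_{i<l\le N:\ |V_l|\ge N}|V_l|\quad\text{on }D_i,\qquad Y:=0\quad\text{outside }\bigcup_iD_i .
\]
Then $1\le Y\le\lambda$ on $\bigcup_iD_i$.

On $D_i$ we amplify on each $J_l$ with $i<l\le N$. By Lemma \ref{l:amp} and Chebyshev's inequality, conditionally on the digits preceding $J_l$,
\[
\E\bigl(V_l^2\1_{\{|V_l|\ge N\}}+\1_{\{|V_l|<N\}}\bigr)\ge(1-N\lambda^{-2})+(1-N^{-2})\ge2(1-N^{-2}).
\]
Since $(1-N^{-2})^N\ge1/2$, it follows that
\begin{equation}\label{EY}
\E Y^2\ge\frac12\sum_{i=1}^N2^{-i}\,4^{i-1}\,2^{N-i}=\frac{N2^N}8 .
\end{equation}

The last interval serves to bring all the large values to the same height. On $J_{N+1}$ put $\beta_k=0$ if $Y=0$, and amplify to level $T=\lambda/Y$ if $Y>0$. In the second case $1\le T\le\lambda$, so by Lemma \ref{l:amp} the conditional probability that $|V_{N+1}|\ge T$ is at least $(1-\lambda^{-1})/(4T^2)\ge Y^2/(8\lambda^2)$. Thus, by \eqref{EY}, the set $E:=\{Y|V_{N+1}|\ge\lambda\}$ satisfies
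\begin{equation}\label{nuE}
\nu(E)\ge\frac{N\,e_N}{64},\qquad e_N:=\frac{2^N}{\lambda^2}\le\frac1{N^2}.
\end{equation}

Consider the function
\[
F:=\lambda^{-1}V_{N+1}\prod_{l=1}^N(1+V_l).
\]
It is a sum of $2^N$ distinct Walsh functions with coefficients $\lambda^{-1}$, so $\|F\|_{L^2(\nu)}^2=e_N$.

Take $1\le i\le N$ and $\Lambda\subset\{i+1,\dots,N\}$. The function
\begin{equation}\label{block}
\lambda^{-1}V_{N+1}\prod_{l\in\Lambda}V_l\ \prod_{l<i}(1+V_l)
\end{equation}
is the part of the expansion of $F$ in which all digits of the index, from position $\min J_i$ on, are prescribed. Such indices form an interval of integers, so \eqref{block} is a difference of two partial sums of $F$.

At a point of $D_i$ choose $\Lambda=\{l: i<l\le N,\ |V_l|\ge N\}$. Then the modulus of \eqref{block} equals $Y|V_{N+1}|/\lambda$. Therefore
\begin{equation}\label{osc}
\sup_{n,n'}|S_nF-S_{n'}F|\ge1\qquad\text{on }E .
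\end{equation}
Note that $e_N$ does not depend on the position or the lengths of the intervals $J_i$.

\subsection{Assembling the blocks}
For $N=2,3,\dots$ in turn, repeat the above construction $q_N:=\lceil1/(N^2e_N)\rceil$ times, each time on the next unused group of indices. This is possible because $\sum_k\theta_k^2=\infty$. It defines a measure $\nu$ with $|\beta_k|\le\theta_k$. By \eqref{nuE},
\[
N^{-2}\le q_Ne_N\le2N^{-2}.
\]

Let $N_p$, $F_p$, $E_p$ be the objects corresponding to the $p$th group. The biases in a group depend only on the digits of this group, so the events $E_p$ are independent. By \eqref{nuE},
\[
\sum_p\nu(E_p)\ge\frac1{64}\sum_NNq_Ne_N=\infty .
\]
By the second Borel--Cantelli lemma, $\nu$-almost every point lies in infinitely many $E_p$.

Put $f:=\sum_pN_p^{1/4}F_p$. The highest non-zero digit of each index in the expansion of $F_p$ belongs to the $p$th group. So the functions $F_p$ occupy disjoint consecutive ranges of indices. In particular they are orthogonal, and
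\[
\|f\|_{L^2(\nu)}^2=\sum_NN^{1/2}q_Ne_N\le2\sum_NN^{-3/2}<\infty .
\]
For the same reason each difference of partial sums of $N_p^{1/4}F_p$ is a difference of partial sums of $f$. So \eqref{osc} gives $\sup_n|S_nf|\ge N_p^{1/4}/2$ on $E_p$. Since $N_p\to\infty$, we conclude that $\sup_n|S_nf|=\infty$ $\nu$-almost everywhere. Theorem \ref{t:sharp} is proved. \qed

\end{document}
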